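# The optimal error term for counting unimodular matrices, and a sharper Gorodnik–Nevo theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $n\ge5$ we count the matrices of $\mathrm{SL}_n(\mathbb Z)$ of norm at most $T$ with error $O(T^{n(n-1)-2})$, uniformly over all cosets of all finite-index subgroups. This error term is best possible. We also obtain an asymptotic formula on individual spheres, improve the error term for every lattice in $\mathrm{SL}_n(\mathbb R)$, $n\geq 5$, and improve the exponent in the Gorodnik–Nevo theorem for arbitrary Hölder well-rounded sets.

## 1. Introduction

### Known results

Let $\Gamma$ be a lattice in a locally compact second countable group $G$ with Haar measure $m$. Let $\mathcal O_r$, $0<r\le r_*$, be nested, symmetric, relatively compact neighbourhoods of the identity with $m(\mathcal O_r)\gg r^\rho$. For a bounded measurable set $\Omega$ put
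$$\Omega_r^+=\mathcal O_r\Omega\mathcal O_r,\qquad \Omega_r^-=\bigcap_{u,v\in\mathcal O_r}u\Omega v .$$
A family of such sets is *Hölder well-rounded with exponent $a$* if $m(\Omega^+_r)\le(1+cr^a)\,m(\Omega_r^-)$ with a fixed $c$.

Let $\pi^0$ be the representation of $G$ on $L^2_0(G/\Gamma)$. Gorodnik and Nevo [GN, Theorem 1.9] count $\Gamma\cap\Omega$ with relative error $O(E^{a/(\rho+a)})$, where $E$ bounds the norms in $\pi^0$ of the averages over the sets $\Omega_r^\pm$. For semisimple $S$-algebraic groups they obtain $E$ from a bound
$$\|\pi^0(1_S)\|\ll m(S)^{1-\kappa}\quad\text{for all bounded measurable }S,\tag{K}$$
with some $0<\kappa<1$ [GN, Theorem 4.5]. When $\pi^0$ is $L^{p+}$, the work of Samei and Wiersma [SW] allows any $\kappa<1/p$. The resulting relative error is $m(\Omega)^{-\kappa a/(\rho+a)}$. I know of no better bound for general well-rounded sets.

The benchmark for this theory [GN, Example 4.3] is the Frobenius ball in $\mathrm{SL}_n(\mathbb R)$:
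$$\#\{\gamma\in\mathrm{SL}_n(\mathbb Z):\|x\gamma y\|\le T\}=c_nT^{n(n-1)}+O(T^{n(n-1)-\delta+\varepsilon}).$$

- Duke, Rudnick and Sarnak [DRS] obtained $\delta=1/(n+1)$, which [GN] matches. Gorodnik, Nevo and Yehoshua [GNY] gained a factor of up to about 2. These results hold for all lattices.
- For $\mathrm{SL}_n(\mathbb Z)$, Blomer and Lutsko [BL] obtained $\delta=1,\ 6/5,\ 5(9-\sqrt{77})/4$ for $n=3,4,5$. For $n\ge6$ they obtained $\delta=n/(2n-1-\sqrt{2n^2-10n-4})$, which tends to $1+1/\sqrt2$. They identify $2(n-1)/(n+1)$ as the natural limit of Selberg's spectral method.
- Chatzakos, Dimakis and Katsivelos [CDK] obtained $\delta=\min(n/2,2)$ for almost all pairs $(x,y)$. Their method gives no specific pair. They also showed that the error at $x=y=I$ is $\Omega(T^{n(n-1)-2})$.

### New results

Put $D=n(n-1)/2$ and $M=n(n+1)/2$.

**Theorem A.** *Let $n\ge5$ and $\Gamma=\mathrm{SL}_n(\mathbb Z)$. Let $A,B$ be positive definite integral symmetric matrices, and put*
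$$F(g)=\operatorname{tr}(g^{\top}AgB),\qquad c_F=c_n(\det AB)^{-(n-1)/2}.$$
*Let $\mathcal C$ be any coset of any finite-index subgroup $\Gamma'\le\Gamma$. The following hold for $N\ge1$, with implied constants depending only on $A$ and $B$.*

*(i) We have*
$$\#\{\gamma\in\mathcal C:F(\gamma)\le N\}=\frac{c_FN^D}{[\Gamma:\Gamma']}+O(N^{D-1}),$$
*and the error is not $o(N^{D-1})$.*

*(ii) For integers $N$, with the singular series $\mathfrak S$ defined in §5,*
$$\#\{\gamma\in\mathcal C:F(\gamma)=N\}=Dc_F\,\mathfrak S(N)N^{D-1}+O\big(N^{D-1-1/(16n^2)}\big).$$
*If $\mathcal C=\Gamma$ and $A=B=I$, then $\mathfrak S(N)\asymp1$ for $N>n$.*

In particular, for $n\ge5$,
$$\#\{\gamma\in\mathrm{SL}_n(\mathbb Z):\|\gamma\|\le T\}=c_nT^{n(n-1)}+O(T^{n(n-1)-2}).$$
This passes the spectral limit of [BL] and determines the exact order of the error.

**Theorem B.** *Let $n\ge3$, let $\Lambda$ be any lattice in $G=\mathrm{SL}_n(\mathbb R)$, and let $x,y\in G$. Normalise $m(G/\mathrm{SL}_n(\mathbb Z))=1$. Uniformly over cosets $\mathcal C$ of finite-index subgroups $\Lambda'\le\Lambda$,*
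$$\#\{\gamma\in\mathcal C:\|x\gamma y\|\le T\}=\frac{c_nT^{n(n-1)}}{m(G/\Lambda')}+O\big(T^{n(n-1)-\delta_n^*+\varepsilon}\big),\qquad \delta^*_n=\frac{n}{2n+1-\sqrt{2n(n-1)}}.$$

For every $n\ge5$, $\delta_n^*$ exceeds the exponent of [BL], and the lattice is now arbitrary.

**Theorem C.** *In the general setting above, assume* (K). *For a Hölder well-rounded family with exponent $a$, as $m(\Omega)\to\infty$,*
$$|\Gamma\cap\Omega|=\frac{m(\Omega)}{m(G/\Gamma)}+O\big(m(\Omega)^{1-\theta+\varepsilon}\big),\qquad\theta=\min\Big(\kappa,\frac{\kappa a}{\rho+\kappa a}\Big).$$

Whenever $\rho>0$, $\theta$ is strictly larger than the exponent $\kappa a/(\rho+a)$ of [GN].

Hypothesis (K) is stronger than the abstract hypothesis of [GN, Theorem 1.9], but it is what [GN, Theorem 4.5] provides. Theorem A needs the integrality of $F$. For $\mathrm{SL}_3(\mathbb Z)$ and $\mathrm{SL}_4(\mathbb Z)$ we do not improve on [BL].

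### Method

We factor $\gamma=\gamma_1\gamma_2$ with both factors of size about $N^{1/4}$. Then $F(\gamma)$ is bilinear in two integral Gram matrices. These Gram matrices are numerous and well spaced enough for a large sieve to control the minor arcs of the circle method. Spectral theory is needed only at low frequencies.

The use of group factorisations to create bilinear forms in the circle method is due to Bourgain and Kontorovich [BK]. Lemma 5 is a form of the Bombieri–Iwaniec double large sieve [BI]. Section 3 follows the strategy of [BL]. The main new ingredients are the spacing estimate of Lemma 4 and the factorisation in Proposition 6.

In §§2–5, $G=\mathrm{SL}_n(\mathbb R)$ with $n\ge3$, $\Gamma=\mathrm{SL}_n(\mathbb Z)$, $m(G/\Gamma)=1$, and $N$ is large. We write $e(t)=e^{2\pi it}$.

## 2. Volumes

For $g\in G$ put
$$\ell(g)=|g^{-1}e_n|,\qquad v(g)=g^{-1}e_n/\ell(g).$$
Thus $\ell(g)$ is the $(n-1)$-volume spanned by the first $n-1$ rows of $g$, and $v(g)$ is a unit normal to these rows. The last row has component $1/\ell(g)$ along $v(g)$.

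**Lemma 1.** *(a) Uniformly in $h\in G$ and $X,V>0$,*
$$\#\{\gamma\in\Gamma:\|h\gamma\|\le X,\ \ell(h\gamma)\le V\}\ll X^{(n-1)^2}V.$$
*(b) $m\{g:\|g\|^2\le N\}=c_nN^D+O(N^{D-n/2})$.*

*Proof.* Let $r$ denote the first $n-1$ rows, and write the last row as $s+v/\ell$ with $s\perp v$. Haar measure is a constant multiple of $\ell^{-1}dr\,ds$.

Let $p_i$ be the distance from the $i$-th row to the span of the earlier rows, so that $\ell=p_1\cdots p_{n-1}$. On $\|r\|\le1$, the image of $dr$ is $\ll\prod p_i^{n-i}dp_i$. Integrating over $p_{n-1}$ first gives
$$\int_{\|r\|\le1,\ \ell\le\Delta}\frac{dr}{\ell}\ll\Delta\int_{[0,1]^{n-2}}\prod_{i\le n-2}p_i^{n-i-2}dp_i\le\Delta.\tag{1}$$

By scaling, $m\{\|g\|\le X,\ \ell(g)\le V\}\ll X^{(n-1)^2}V$. For a small fixed neighbourhood $\mathcal O$ of the identity, the sets $h\gamma\mathcal O$ are disjoint. Right multiplication by $\mathcal O$ changes $\|\cdot\|$ and $\ell$ by a factor of at most 2. This proves (a).

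The volume in (b) is a constant multiple of
$$N^D\int(1-\|r\|^2-N^{-n}\ell^{-2})_+^{(n-1)/2}\,\frac{dr}\ell .$$
Deleting $N^{-n}\ell^{-2}$ changes the integral by $\ll\int_{\|r\|\le1}\min(1,N^{-n}\ell^{-2})\,dr/\ell$. By (1) this is $\ll N^{-n/2}$. ∎

## 3. Low frequencies, and the proof of Theorem B

Fix a real smooth function $\psi$ supported in $[-1,1]$ with $\int\psi=1$. Put
$$\Phi_{N,H}(s)=\int 1_{s\le N+Hu}\,\psi(u)\,du,\qquad b_j=\tfrac12j(2n+1-j)-\tfrac12D-1 .$$

**Proposition 2.** *In the setting of Theorem B, let $1\le H\le N/2$ and $f(g)=\Phi_{N,H}(\|g\|^2)$. Uniformly in $\mathcal C$,*
$$\sum_{\gamma\in\mathcal C}f(x\gamma y)-\frac{\int f\,dm}{m(G/\Lambda')}\ll N^{D+\varepsilon}\max_{1\le j\le n-1}N^{-nj/4}\big(1+(N/H)^{b_j}\big).$$

*Proof.* We use three standard facts.

1. By the pre-trace formula and Cauchy–Schwarz, the left side is bounded by $\int|\tilde f(\mu)|\,d\nu(\mu)$. Here $\tilde f$ is the spherical transform, and $\nu$ is the sum of the spectral measures at the two base points, with the constant function removed. It is carried by the parameters $\mu\in\mathbb C^n$, $\sum\mu_i=0$, of nontrivial spherical unitary representations.

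2. For real $\tau$ one has $\nu\{\mu:|\operatorname{Im}\mu-\tau|\le1\}\ll\prod_{i<k}(1+|\tau_i-\tau_k|)$ [BL, Lemma 1]. The proof there uses the lattice only through the number of $\gamma$ with $x\gamma x^{-1}$ or $y^{-1}\gamma y$ in a fixed compact set. It therefore applies to every lattice. For $\mathcal C=\gamma_0\Lambda'$, the relevant numbers are bounded by those for $\Lambda$, so the bound is uniform in $\mathcal C$.

3. By Vogan's classification [V], a spherical unitary parameter is a concatenation of strings $it+(\frac{l-1}2,\frac{l-3}2,\dots,\frac{1-l}2)$ with $t$ real, and of pairs consisting of one such string shifted by $+s$ and by $-s$, where $0<s<1/2$. A single string of length $n$ gives the trivial representation.

By fact 3, each nontrivial $\mu$ admits $k\in\{1,\dots,n-1\}$ such that $k$ of its coordinates have the same imaginary part and
$$\vartheta:=\max_i|\operatorname{Re}\mu_i|\le(k-1)/2.$$
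Indeed, take $k=l$ if the maximum occurs in a string, and $k=l+1$ if it occurs in a pair. Say that $\mu$ has type $j=n-k$.

The parameters of type $j$ with $|\mu|\le Y$, where $Y\ge1$, are covered by $O(Y^j)$ unit balls. By fact 2, their total mass is
$$\ll Y^{j+D-k(k-1)/2}=Y^{j(2n+1-j)/2}.\tag{2}$$

Integrating over the $D$ entries above the diagonal in Iwasawa coordinates gives
$$\tilde f(\mu)=c\int\Phi^\sharp(\|z\|^2)\,z^{-\mu}\,dz,\qquad\Phi^\sharp(s)=\int(N+Hu-s)_+^{D/2}\psi(u)\,du .$$
Here $dz$ is Haar measure on the positive diagonal subgroup of $G$.

The function $\Phi^\sharp$ vanishes for $s>N+H$, and its $i$-th derivative is $\ll(H+|N-s|)^{D/2-i}$. On $s\ge0$, split it smoothly into $O(\log N)$ pieces indexed by dyadic $U\in[H,N]$. The piece $U$ is supported in $|s-N|\ll U$ and has $i$-th derivative $\ll U^{D/2-i}$. For this piece:

- The relevant $z$ have measure $\ll(U/N)(\log N)^{n-1}$. Indeed $\log\|z\|^2$ is convex in $\log z$. Its sublevel set at a large height $L$ has diameter $O(L)$, and raising $L$ by $t\le1$ keeps this set inside its dilate by $1+O(t/L)$.
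- Since $\prod z_i=1$, we have $|z^{-\mu}|=\prod z_i^{\vartheta-\operatorname{Re}\mu_i}\le\|z\|^{n\vartheta}\ll N^{n\vartheta/2}$.
- Each derivative in $\log z$ costs a factor $O(N/U)$.

Integration by parts therefore bounds the transform of this piece, for any $K$, by
$$\ll N^{D/2+n\vartheta/2+\varepsilon}\,(U/N)^{D/2+1}\,(1+|\mu|U/N)^{-K}.$$
For type $j$ we have $D/2+n\vartheta/2\le D-nj/4$. Integrating with (2) gives $O(N^{D-nj/4+\varepsilon}(N/U)^{b_j})$. Now sum over $U$ and $j$. ∎

*Proof of Theorem B.* Take $\psi\ge0$, $N=T^2$ and $N/H=T^{\delta_n^*}$. Note that $\delta_n^*<\min(2,n/2)$. We have
$$\Phi_{N-H,H}(s)\le1_{s\le N}\le\Phi_{N+H,H}(s).$$
By Lemma 1(b), both smoothed volumes equal $c_nN^D(1+O(H/N))$. Moreover
$$b_j+1=\tfrac j2\big(2n+1-j-D/j\big)\le\tfrac j2\big(2n+1-2\sqrt D\big)=\frac{nj}{2\delta_n^*}.$$
Hence the error in Proposition 2 is $O(N^{D+\varepsilon}H/N)$. ∎

## 4. The exponential sum

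### Spacing of Gram matrices

Write $Q(\gamma)=\gamma B\gamma^\top$.

**Lemma 3.** *Fix an $(n-1)\times(n-1)$ matrix $Q_0$ of determinant $d\ge1$. Among the $\gamma\in\Gamma$ for which $Q(\gamma)$ has upper left block $Q_0$, the first $n-1$ rows take only $O(d^\varepsilon)$ values.*

*Proof.* Write $Q(\gamma)=\begin{pmatrix}Q_0&b\\b^\top&c\end{pmatrix}$ and $d_0=\det B$. Then
$$d_0=d\,(c-b^\top Q_0^{-1}b).$$
So $b$ determines $Q(\gamma)$, which determines $\gamma$ up to the finite group of integral automorphisms of $B$.

Adding earlier rows to the last row changes $b$ by an arbitrary element of $Q_0\mathbb Z^{n-1}$. It therefore suffices to count the possible classes of $b$ in the group $\mathcal A=\mathbb Z^{n-1}/Q_0\mathbb Z^{n-1}$, which has order $d$.

The quadratic form $\phi(b)=d\,b^\top Q_0^{-1}b \bmod d$ is well defined on $\mathcal A$, and our classes satisfy $\phi(b)=-d_0$. Fix one solution $b$. If $tb=0$ in $\mathcal A$, then $t\phi(b)=0$, so $d\mid td_0$. Thus $\langle b\rangle$ has index $k\le d_0$ in $\mathcal A$.

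Any solution $b'$ satisfies $kb'=tb$ for some $t\bmod d$, and then $d_0t^2\equiv d_0k^2\pmod d$. Since $k$ and $d_0$ are bounded, there are $O(d^\varepsilon)$ such $t$. Each gives at most $k^{n-1}$ classes $b'$. ∎

For a positive diagonal matrix $z\in G$ put $L(z)=\prod_{i\le j}\max(1,z_iz_j)$.

**Lemma 4.** *Fix $C\ge1$. Let $X\ge2$, $q\in\mathbb N$, $\lambda\ge1$ and $R=q\lambda\le2X^2$. Call $\gamma,\gamma'$ close if*
$$Q(\gamma)\equiv Q(\gamma')\pmod q,\qquad|z(Q(\gamma)-Q(\gamma'))z|_\infty\le X^2/\lambda .$$
*The set $\{\gamma\in\Gamma:\|z\gamma\|\le CX\}$ splits into $O(\log X)$ classes, each containing $O(X^{4D+\varepsilon}R^{-D}L(z))$ close pairs.*

*Proof.* After a signed permutation of the rows, assume that $z_n=\min z_i\le1$. The rows of $\gamma$ satisfy $1\le|r_i|\le CX/z_i$. If the set is nonempty, it follows that $z_i\ll X$, that $z_n\gg X^{1-n}$, and that all entries of $\gamma$ are $O(X^n)$.

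The quantity $\ell(z\gamma)=\ell(\gamma)/z_n$ lies in $[1,(CX)^{n-1}]$. Split the set into dyadic classes $\ell(z\gamma)\asymp V$. By Lemma 1(a), a class has $O(X^{(n-1)^2}V)$ elements. Fix one element $\gamma$, and count the $\gamma'$ in the same class that are close to it.

The $(i,j)$ entry of $Q(\gamma')$ has $O(1+X^2/(Rz_iz_j))$ possible values. We have $X^2/R\ge1/2$ and $\prod_{i\le j<n}z_iz_j=z_n^{-n}$. So the number of possible upper left blocks is
$$\ll\prod_{i\le j<n}\frac{X^2}{Rz_iz_j}\max(1,z_iz_j)\le(X^2/R)^Dz_n^nL(z).$$
By Lemma 3, each block leaves $O(X^\varepsilon)$ choices for the first $n-1$ rows of $\gamma'$.

The last row lies in a fixed coset of the lattice generated by those rows, and has length at most $CX/z_n$. This lattice has covolume $\asymp Vz_n$ and a basis of vectors of length at most $CX/z_n$. Packing fundamental parallelepipeds shows that the number of possible last rows is
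$$\ll\frac{(X/z_n)^{n-1}}{Vz_n}.$$
Multiply the four counts. The factors $V$ and $z_n^n$ cancel, and $(n-1)^2+(n-1)=2D$. ∎

### A bilinear inequality

We use the following *separation of variables*. On a bounded set, a smooth function of $(x,y)\in\mathbb R^k\times\mathbb R^l$ is an integral of functions $e(s\cdot x)e(t\cdot y)$ against a finite measure. This follows by inserting a cutoff and applying Fourier inversion. The mass of the measure is bounded in terms of finitely many derivatives.

**Lemma 5.** *Let $(P_s,\xi_s)$ and $(Q_t,\eta_t)$ be finite families of pairs of symmetric $n\times n$ matrices. Assume that $P_s,Q_t$ are integral and that $\xi_s,\eta_t$ are real with entries $O(1)$. Let $(a,q)=1$, $\omega\in\mathbb R$ and $\lambda=1+|\omega|$.*

*Let $E_1$ count the pairs $(s,s')$ with $P_s\equiv P_{s'}\pmod q$ and $|\xi_s-\xi_{s'}|_\infty\le1/\lambda$. Define $E_2$ in the same way for the second family. If $|u_s|,|w_t|\le1$, then*
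$$\Big|\sum_{s,t}u_sw_t\,e\Big(\frac aq\operatorname{tr}P_sQ_t+\omega\operatorname{tr}\xi_s\eta_t\Big)\Big|^2\ll(q\lambda)^ME_1E_2 .$$

*Proof.* Write $\lambda\xi=k+\xi'$ and $\lambda\eta=l+\eta'$, where $k,l$ are integral symmetric matrices and $\xi',\eta'$ have entries in $[0,1)$. Then
$$\omega\operatorname{tr}\xi\eta=\frac\omega{\lambda^2}\operatorname{tr}kl+\frac\omega\lambda\operatorname{tr}\Big(\xi'\eta+\frac k\lambda\eta'\Big).$$
The last term is a polynomial with bounded coefficients in bounded variables. Separation of variables absorbs its exponential into $u_s$ and $w_t$.

Group the terms according to $(P\bmod q,k)$ and $(Q\bmod q,l)$. The resulting coefficient vectors have squared norms at most $E_1$ and $E_2$. The matrix of the bilinear form is a tensor product, over the $M$ entries of a symmetric matrix, of the matrices
$$\big(e(caxy/q)\big)_{x,y\bmod q}\quad\text{and}\quad\big(e(c\omega xy/\lambda^2)\big)_{|x|,|y|\ll\lambda},\qquad c\in\{1,2\}.$$

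The first has norm at most $\sqrt{2q}$, by orthogonality. The second has norm $O(\sqrt\lambda)$. This is trivial if $|\omega|\le1$. Otherwise, split the range of $x$ into $O(1)$ intervals on which the points $c\omega x/\lambda^2$ are $\gg1/\lambda$ apart modulo 1, and apply the classical large sieve inequality. ∎

### The main estimate

Fix a smooth $W:\mathbb R\to[0,1]$ supported in $[1/4,4]$ and equal to 1 on $[1/2,2]$. With $F$ and $\mathcal C$ as in Theorem A, put
$$S(\alpha)=\sum_{\gamma\in\mathcal C}W(F(\gamma)/N)\,e(\alpha F(\gamma)).$$

**Proposition 6.** *Let $\alpha=a/q+\beta$ with $(a,q)=1$, and suppose that $R:=q(1+N|\beta|)\le2\sqrt N$. Uniformly in $\mathcal C$,*
$$S(\alpha)\ll N^{D+\varepsilon}R^{-n(n-3)/4}+N^{D-n/4}.$$

*Proof.* Put $X=N^{1/4}$.

**Step 1: a partition of unity on factorisations.** If $g=g_1g_2$, then $g^{-1}e_n=\ell(g_1)\,g_2^{-1}v(g_1)$. Hence
$$\frac{\ell(g)}{\ell(g_1)}=|g_2^{-1}v(g_1)|=\frac1{|g_2v(g)|}.\tag{3}$$
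Define
$$\Psi(g_1,g_2)=1_{\|g_2\|\le2nX}\;W\big(X^{1-n}|g_2^{-1}v(g_1)|\big).$$
By (3),
$$J:=\int_G\Psi(gh^{-1},h)\,dh=\int_{\|h\|\le2nX}W\big(X^{1-n}/|hv(g)|\big)\,dh .$$
By right $\mathrm{SO}(n)$-invariance, $J$ does not depend on $g$. To bound it below, take $v(g)=e_n$ and $h=u\operatorname{diag}(X,\dots,X,X^{1-n})$ with $u$ near the identity. This gives $J\gg1$.

Suppose that $\Psi(g_1,g_2)\ne0$, $\|g\|\ll X^2$ and $\ell(g)\ge X^{n-2}$. We claim that $\|g_1\|\le C_1X$ for a constant $C_1$.

Right multiplication by $g_2$ maps $v(g_1)^\perp$ onto $v(g)^\perp$. It has norm $O(X)$, and by (3) it multiplies $(n-1)$-volumes by a factor $\gg X^{n-1}$. So its inverse has norm $O(1/X)$ on $v(g)^\perp$. Each row of $g$ is a vector in $v(g)^\perp$ of length $O(X^2)$, plus a vector of length at most $1/\ell(g)\le X^{2-n}$. Since $\|g_2^{-1}\|\ll X^{n-1}$, each row of $g_1=gg_2^{-1}$ has length $O(X)$. This proves the claim.

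Put $\Psi_1=1_{\|g_1\|\le C_1X}\Psi$. For $\gamma$ occurring in $S(\alpha)$, the number $J^{-1}\int\Psi_1(\gamma h^{-1},h)\,dh$ lies in $[0,1]$. It equals 1 unless $\ell(\gamma)<X^{n-2}$. By Lemma 1(a), the number of exceptions is
$$\ll X^{2(n-1)^2+n-2}=N^{D-n/4}.$$
Folding the integral over $G$ to $G/\Gamma$ now gives
$$S(\alpha)=J^{-1}\int_{G/\Gamma}\mathcal B(h)\,dh+O(N^{D-n/4}),\tag{4}$$
where
$$\mathcal B(h)=\sum_{\substack{\gamma_1,\gamma_2\in\Gamma\\ \gamma_1\gamma_2\in\mathcal C}}\Psi_1(\gamma_1h^{-1},h\gamma_2)\,W\Big(\frac{F(\gamma_1\gamma_2)}N\Big)\,e\big(\alpha F(\gamma_1\gamma_2)\big).$$

**Step 2: the bilinear form.** By reduction theory we may take $h=kzu$ in a Siegel set. Here $k\in\mathrm{SO}(n)$, $z$ is positive diagonal with $z_i\le\frac2{\sqrt3}z_{i+1}$, and $u$ is bounded and upper unitriangular. Then $hz^{-1}$ is bounded. So the terms of $\mathcal B(h)$ satisfy
$$\|z^{-1}\gamma_1^\top\|\ll X,\qquad\|z\gamma_2\|\ll X.\tag{5}$$
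In particular $\mathcal B(h)=0$ unless $X^{-1}\ll z_i\ll X$ for all $i$.

Put $g_1=\gamma_1h^{-1}$ and $g_2=h\gamma_2$. Each of the two indicator functions in $\Psi_1$ depends on only one of these. The rest of the weight is a fixed smooth function of the bounded variables
$$(g_1/X,\ v(g_1))\quad\text{and}\quad(g_2/X,\ X^{1-n}g_2^{-1}).$$
By separation of variables, we may replace the weight by $u(\gamma_1)w(\gamma_2)$, where $|u|,|w|\le1$ and both are supported on (5).

Put $P=\gamma_1^\top A\gamma_1$ and $Q=\gamma_2B\gamma_2^\top$. The matrices $\xi=z^{-1}Pz^{-1}/X^2$ and $\eta=zQz/X^2$ are bounded, and
$$\alpha F(\gamma_1\gamma_2)=\alpha\operatorname{tr}PQ=\frac aq\operatorname{tr}PQ+N\beta\operatorname{tr}\xi\eta .$$

Split $\gamma_2$ into the classes of Lemma 4, with $\lambda=1+N|\beta|$. Split $\gamma_1^\top$ in the same way, with $(z^{-1},A)$ in place of $(z,B)$.

Write $\mathcal C=\gamma_0\Gamma'$; a right coset is a left coset of a conjugate subgroup. The condition $\gamma_1\gamma_2\in\mathcal C$ says that $\gamma_2\Gamma'=\gamma_1^{-1}\gamma_0\Gamma'$. For each value $c$ of this common coset, apply Lemma 5 with $\omega=N\beta$. Summing over $c$ costs nothing, because
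$$\sum_c(E_{1,c}E_{2,c})^{1/2}\le(E_1E_2)^{1/2}.$$
Also $L(z^{-1})=L(z)$, since $\prod_{i\le j}z_iz_j=1$. Lemma 4 therefore gives
$$\mathcal B(h)\ll X^{4D+\varepsilon}R^{M/2-D}L(z)\ll N^{D+\varepsilon}R^{-n(n-3)/4}L(z).\tag{6}$$

**Step 3: the cusp.** Let $t_i=\log z_i$, so that $\sum t_i=0$. We claim that
$$\log L(z)=\tfrac12\sum_{i\le j}|t_i+t_j|\le\sum_{i<j}|t_i-t_j|.\tag{7}$$
On a Weyl chamber the right side is linear and the left side is sublinear. So it suffices to check the extreme rays, on which $t$ has $k$ entries equal to $n-k$ and $n-k$ entries equal to $-k$. Replacing $t$ by $-t$, we may assume that $k\le n/2$.

The left side equals the sum of the negative parts of the $t_i+t_j$, which is $k(n-k)(n-k+1)$. The right side is $k(n-k)n$. This proves (7).

On the Siegel set, Haar measure has density $\prod_{i<j}z_i/z_j\ll\exp(-\sum_{i<j}|t_i-t_j|)$. By (7), the integral of $L(z)$ over the range $|t_i|\ll\log X$ is $O((\log X)^{n-1})$. Inserting (6) into (4) finishes the proof. ∎

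## 5. Proof of Theorem A

Now $n\ge5$, so $n(n-3)/4\ge5/2$ and $\delta_n^*>1$. Put $\sigma=1/(4n^2)$.

### Removing the factor $N^\varepsilon$

The form $F(g)$ is a constant multiple of $\|xgy\|^2$, where $x,y\in G$ are proportional to $A^{1/2},B^{1/2}$. By Theorem B, every coset of every finite-index subgroup $\Gamma''$ contains
$$c_Ft^D/[\Gamma:\Gamma'']+O(t^{D-1/2})$$
elements with $F\le t$, uniformly in the coset.

Apply this to the at most $q^{n^2}$ cosets of $\Gamma_q'=\{\gamma\in\Gamma':\gamma\equiv I\bmod q\}$ contained in $\mathcal C$. Partial summation gives
$$S(a/q+\beta)=s(q,a)I(\beta)+O(R^{n^2}N^{D-1/2}),\tag{8}$$
where
$$s(q,a)=\frac1{[\Gamma:\Gamma_q']}\sum_{\gamma\in\mathcal C/\Gamma_q'}e\Big(\frac{aF(\gamma)}q\Big),\qquad I(\beta)=Dc_F\int W(t/N)\,t^{D-1}e(\beta t)\,dt .$$
Clearly $|s(q,a)|\le1$, $I(0)\asymp N^D$, and $I(\beta)\ll N^D(1+N|\beta|)^{-3}$.

Following a device of Birch [B], compare (8) with Proposition 6 at $\beta=0$ and $N=q^{1/\sigma}$. This gives $s(q,a)\ll q^{-9/4}$, uniformly in $\mathcal C$. We deduce that
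$$S(a/q+\beta)\ll N^DR^{-9/4}\qquad(R\le2\sqrt N).\tag{9}$$
For $R\le N^\sigma$ this follows from (8). For $R>N^\sigma$ it follows from Proposition 6, since $n/4>9/8$.

### Proof of (i)

Since $F$ takes integer values, the counting function is constant on each interval $[k,k+1)$. The main term changes by $\gg k^{D-1}/[\Gamma:\Gamma']$ on this interval. So the error is not $o(N^{D-1})$. For the same reason, it suffices to prove the upper bound for $N\in\frac12+\mathbb Z$.

Choose $\psi$ with $\int u\psi=\int u^2\psi=0$, and put
$$\mathcal N_H=\sum_{\gamma\in\mathcal C}\Phi_{N,H}(F(\gamma)).$$
Then $\mathcal N_{1/2}$ is exactly the count we want. Let $H_0\asymp N^{5/9}$ be a power of 2.

*The scale $H_0$.* By Lemma 1(b) and the vanishing moments of $\psi$,
$$\int_G\Phi_{N,H_0}(F(g))\,dg=c_FN^D+O(N^{D-3}H_0^3+N^{D-n/2})=c_FN^D+O(N^{D-1}).$$
The error in Proposition 2 is $O(N^{D-1})$ provided that $nj/4>1$ and $\frac49b_j<\frac{nj}4-1$ for all $j$. The first inequality is clear. The second is equivalent to
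$$(7n+8)j-8j^2+20<4n(n-1).$$
The left side is at most $(7n+8)^2/32+20$. So it suffices that $79n^2-240n-704>0$, which holds for $n\ge5$. Therefore
$$\mathcal N_{H_0}=\frac{c_FN^D}{[\Gamma:\Gamma']}+O(N^{D-1}).\tag{10}$$

*The scales $1/2\le H<H_0$.* We have $\Phi_{N,H}(s)-\Phi_{N,2H}(s)=\varphi((s-N)/H)$ for a fixed smooth $\varphi$ supported in $[-2,2]$. Its Fourier transform satisfies
$$\hat\varphi(t)=\frac{\hat\psi(2t)-\hat\psi(t)}{2\pi it}\ll w(t):=\min(t^2,t^{-2}).$$
Since $W(s/N)=1$ for $|s-N|\le2H$, Fourier inversion gives
$$|\mathcal N_H-\mathcal N_{2H}|\ll H\int_{\mathbb R}w(H\alpha)\,|S(\alpha)|\,d\alpha .$$

By Dirichlet's theorem, every $\alpha$ equals $a/q+\beta$ with $(a,q)=1$, $q\le\sqrt N$ and $|\beta|\le1/(q\sqrt N)$. So (9) applies. The arc with $a=0$ contributes
$$\ll N^DH\int_{\mathbb R} w(H\alpha)\,(N|\alpha|)^{-9/4}d\alpha\ll N^D(H/N)^{9/4}.$$
On the other arcs $|\alpha|\asymp|a|/q$. They contribute
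$$\ll N^{D-1}H\sum_{q\ge1}q^{-9/4}\sum_{a\ne0}w(Ha/q)\ll N^{D-1}H\sum_{q\ge1}q^{-9/4}\min\Big(\frac qH,\frac{q^2}{H^2}\Big)\ll N^{D-1}H^{-1/4}.$$

Sum over dyadic $H$, and use $(H_0/N)^{9/4}\asymp N^{-1}$. This gives $\mathcal N_{1/2}-\mathcal N_{H_0}\ll N^{D-1}$. Together with (10), this proves (i). ∎

### Proof of (ii)

The count equals $\int_0^1S(\alpha)e(-N\alpha)\,d\alpha$. Define the absolutely convergent series
$$\mathfrak S(N)=\sum_{q\ge1}\ \sum_{\substack{a\bmod q\\(a,q)=1}}s(q,a)\,e(-aN/q).$$

The triples $(q,a\bmod q,\beta)$ with $R\le U$ have total measure $O(U^2/N)$. The arcs with $R\le N^\sigma$ are disjoint. By (9), their complement contributes $O(N^{D-1-\sigma/4})$.

On these arcs we insert (8), at a total cost of $O(N^{D-5/4+2\sigma})$. Since $s(q,a)I(\beta)\ll N^DR^{-9/4}$, extending the main term to all $q$ and $\beta$ costs $O(N^{D-1-\sigma/4})$. Finally,
$$\int_{\mathbb R} I(\beta)e(-N\beta)\,d\beta=Dc_FN^{D-1}.$$
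This proves the asymptotic formula.

Now let $\mathcal C=\Gamma$ and $A=B=I$. The group $\Gamma$ surjects onto $\mathrm{SL}_n(\mathbb Z/q)$, so the Chinese remainder theorem gives $\mathfrak S(N)=\prod_p\mathfrak S_p$, where
$$\mathfrak S_p=\lim_{k\to\infty}p^k\operatorname{Prob}\{g\in\mathrm{SL}_n(\mathbb Z_p):F(g)\equiv N\bmod p^k\}=1+O(p^{-5/4}).$$
It remains to bound each $\mathfrak S_p$ below, independently of $N>n$.

By the four squares theorem there is an integral upper unitriangular matrix $g_0$ with $(1,2)$ entry 1 and $F(g_0)=N$. Let $g\equiv g_0\pmod{p^3}$, and let $c_1,c_2$ be the first two columns of $g$. Then $F(g)\in N+2p^3\mathbb Z_p$, the product $c_1\cdot c_2$ is a unit, and
$$F(g(I+tE_{12}))=F(g)+2t\,c_1\cdot c_2+t^2c_1\cdot c_1 .$$
By Hensel's lemma this equals $N$ for some $t_0\in p^3\mathbb Z_p$. It is then congruent to $N$ modulo $p^k$ whenever $t\equiv t_0\pmod{p^k}$. Averaging over $g$ and $t\in p^3\mathbb Z_p$ gives $\mathfrak S_p\ge|\mathrm{SL}_n(\mathbb Z/p^3)|^{-1}$. ∎

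## 6. Proof of Theorem C

We return to the general setting of §1. The idea is to apply (K) to thin boundary layers, so that the finest smoothing is paid for only on a set of small measure.

Put
$$\mathcal E_{x,y}(f)=\sum_{\gamma\in\Gamma}f(x\gamma y^{-1})-\frac{\int f\,dm}{m(G/\Gamma)},\qquad\chi_r=\frac{1_{\mathcal O_r}}{m(\mathcal O_r)},\qquad T_rf=\chi_r*f*\chi_r .$$
Let $\phi_x(g\Gamma)=\sum_\gamma\chi_r(g\gamma x^{-1})$, and let $\phi^0_x$ be its projection to $L^2_0(G/\Gamma)$. Unfolding gives
$$\mathcal E_{x,y}(T_rf)=\iint\chi_r(u)\chi_r(v)\,\mathcal E_{ux,vy}(f)\,du\,dv=\langle\pi^0(f)\phi^0_y,\phi^0_x\rangle.\tag{11}$$

For $x$ in a fixed compact set, discreteness of $\Gamma$ gives $\|\phi_x\|_\infty\ll r^{-\rho}$. Since $\|\phi_x\|_1=1$, we get $\|\phi_x\|_2^2\ll r^{-\rho}$.

If $f$ is real and $|f|\le1_S$, then (K), applied to the superlevel sets of $\pm f$, gives $\|\pi^0(f)\|\ll m(S)^{1-\kappa}$. Hence, for $x,y$ in any fixed compact set,
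$$\mathcal E_{x,y}(T_rf)\ll r^{-\rho}m(S)^{1-\kappa}.\tag{12}$$

Now let $f=1_\Omega$, $V=m(\Omega)$ and $\partial_r=\Omega^+_r\setminus\Omega_r^-$. Then $m(\partial_r)\le cr^aV$. Both $f$ and $T_rf$ lie between $1_{\Omega_r^-}$ and $1_{\Omega_r^+}$. Both also lie between $T_r1_{\Omega_r^-}$ and $T_r1_{\Omega_r^+}$. Therefore
$$|f-T_rf|\le1_{\partial_r}\quad\text{and}\quad|f-T_rf|\le T_r1_{\partial_r}.\tag{13}$$

Fix a large integer $J$. Put $r=V^{-\kappa/(\rho+\kappa a)}$ and $r_j=r^{j/J}$. For large $V$ we have $r_1\le r_*$. We use the telescoping identity
$$f=(f-T_{r}f)+\sum_{j=1}^{J-1}T_{r_J}\cdots T_{r_{j+1}}(f-T_{r_j}f)+T_{r_J}\cdots T_{r_1}f .$$

Apply $\mathcal E_{e,e}$ to each term. By (12) and the second inequality in (13), the first term contributes
$$\ll r^aV+r^{-\rho}(r^aV)^{1-\kappa}\ll r^aV.$$

In the other terms, (11) shows that all operators except the innermost one merely average the base points over a fixed compact set. By (12) and the first inequality in (13), these terms contribute
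$$\ll_J\sum_{j=0}^{J-1}r_{j+1}^{-\rho}(r_j^aV)^{1-\kappa}\ll_J r^{-\rho/J}V^{1-\kappa}\big(1+r^{a(1-\kappa)-\rho}\big)=r^{-\rho/J}\big(V^{1-\kappa}+r^aV\big).$$
Since $r^{-\rho/J}\le V^{1/J}$, taking $J>1/\varepsilon$ completes the proof. ∎
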